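\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\double}[3]{{#1}\backslash{#2}/{#3}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}

\title{A Root System Criterion for Generic Stabilizers and
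Unramified Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a compact Lie group and $V$ a real $K$-module with principal
stabilizer $S$. We compute the half-sum of the positive roots of $S$
from the roots of $K$ and the weights of $V$. This proves a conjecture
of Benoist and Kobayashi on orthogonal representations. Combining the
result with an analysis of double cosets, we prove Clozel's conjecture
on restriction and induction for all unitary degenerate principal
series of split $p$-adic groups. In particular Clozel's conjecture
holds whenever the given representation belongs to a group of type $A$.
\end{abstract}

\section{Statement of results}

Let $K$ be a compact connected Lie group, let $V$ be a finite
dimensional real $K$-module, and let $S$ be a principal stabilizer,
that is, the stabilizer of a generic vector. Fix an invariant inner
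product on $\f k$, a Cartan subalgebra $\f t$ and a set of positive
roots. We regard roots and weights as vectors in $\f t$ and write
$\rho_K$ for half the sum of the positive roots. The same construction,
with the restricted inner product, gives a vector
$\rho_S\in\f s\subseteq\f k$, defined up to conjugacy. It is zero
exactly when $\f s$ is abelian.

For $\nu,Y\in\f k$ we set $\ip\nu Y_K=\max_{k\in K}\ip{\Ad(k)\nu}{Y}$.
We let $r_V(Y)$ be one quarter of the sum of the absolute values of the
eigenvalues of $Y$ on $V_\C$. Thus $r_{\f k}(Y)=\ip{\rho_K}{Y}_K$. On
$\f t$ the function $r_V$ is the support function of the polytope
\[
Z_V=\sum_{\pm\mu}\,[-\mu/2,\ \mu/2],
\]
which has one summand for each pair of opposite nonzero weights of
$V_\C$, counted with multiplicity.

If $U$ is a module for a complex semisimple Lie algebra $\f h$, we let
$\varrho_U(Y)$ be half the sum of the absolute values of the real parts
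of the eigenvalues of $Y\in\f h$ on $U$. We call $U$ orthogonal if it
has a nondegenerate invariant symmetric bilinear form. Part (iii) of
the next theorem is the conjecture of Benoist and Kobayashi \cite{BK3}.

\begin{theorem}\label{main}
Let $z$ be the point of $Z_V$ nearest to $\rho_K$.
\begin{enumerate}
\item The vector $\rho_K-z$ is conjugate under $K$ to $\rho_S$.
\item We have $r_{\f k}(Y)-r_V(Y)\le\ip{\rho_S}{Y}_K$ for all
$Y\in\f k$, with equality at $Y=\rho_S$.
\item Let $U$ be an orthogonal module for a complex semisimple Lie
algebra $\f h$. The stabilizer in $\f h$ of a generic vector of $U$ is
abelian if and only if $\varrho_{\f h}\le\varrho_U$.
\end{enumerate}
\end{theorem}

For instance, if $K=G_2$ and $V=\R^7$, then $z$ is half the sum of the
short positive roots. So $\rho_K-z$ is half the sum of the long ones,
in agreement with $S=\SU_3$.

We now describe the notation for the second theorem. Let $F$ be a
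finite extension of $\Q_p$ with uniformizer $\varpi$ and residue field
of order $q$. Let $H\le G$ be split connected reductive groups over
$F$, with split maximal tori $T_H\le T_G$. For either group $D$ we
write $W_D$ for the Weyl group and $\f a_D$ for $X_*(T_D)\otimes\R$,
and we set $\ip\nu\lambda_D=\max_{w\in W_D}\ip{\nu}{w\lambda}$. We use
the same notation for Levi subgroups.

An irreducible representation of $D(F)$ is unramified if it has a
nonzero vector fixed by a chosen hyperspecial subgroup $D_\cO$. It then
has a Satake parameter in the dual torus $\check T_D$, defined up to
$W_D$. Let $L\ge T_D$ be a Levi subgroup. We say that the
representation has \emph{type $L$} if its parameter is $q^{\rho_L}t$,
with $t$ in the maximal compact subgroup of the center $Z(\check L)$.
These are the unramified constituents of the representations
parabolically induced from unitary unramified characters of $L(F)$.
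They have Arthur parameters whose $\SL_2$ is principal in $\check L$,
and the orbit $W_D\rho_L$ determines this $\SL_2$ up to conjugacy.

Let $(E,D)$ be $(G,H)$ or $(H,G)$. Let $P\ge T_E$ be a parabolic
subgroup of $E$ with Levi factor $M\ge T_E$, and let $\psi$ be a
unitary character of $M(F)$. Table~\ref{cases} defines a unitary
representation $\Pi$ of $D(F)$ in each case. For $\lambda\in\f a_H$ set
\begin{equation}\label{criterion}
c(\lambda)=\ip{\rho_H}{\lambda}_H+\ip{\rho_M}{\lambda}_E
-\ip{\rho_G}{\lambda}_G .
\end{equation}
We use a $W_D$-invariant inner product to identify $\f a_D$ with its
dual.

\begin{table}[ht]
\caption{The two operations}\label{cases}
\[
\begin{array}{lccl}
\hline
\text{Operation} & E & D & \Pi\\
\hline\hline
\text{restriction} & G & H &
 \big(\Ind_{P(F)}^{G(F)}\psi\big)\big|_{H(F)}\rule{0pt}{3.2ex}\\[1ex]
\text{induction} & H & G &
 \Ind_{H(F)}^{G(F)}\Ind_{P(F)}^{H(F)}\psi\\[1ex]
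\hline
\end{array}
\]
\end{table}

\begin{theorem}\label{spectrum}
The function $2c(\lambda)-|\lambda|^2$ attains a maximum on $\f a_H$,
and the points where it does so lie in one orbit $W_D\lambda_0$. Every
unramified irreducible representation of $D(F)$ which is weakly
contained in $\Pi$ has type $L$, for a Levi subgroup $L$ with
$\rho_L\in W_D\lambda_0$.
\end{theorem}

Tensor products are covered by restricting from $H\times H$ to its
diagonal. We make no assumption on the number of double cosets of $H$
and $P$, and $G/H$ need not be spherical.

\section{History and preliminaries}

Our method resembles that of Duckworth's classification of the finite
double coset collections $\double HGP$, with $G$ classical and $H$
reductive of maximal rank \cite{duckworth}. He detects infiniteness by
a signed count of roots belonging to $G$, to $H$ and to a Levi factor
of $P$ (Theorem~3 there). In the remaining cases he descends to a
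smaller group acting on a smaller space, for example to the stabilizer
of a definite $1$-space (Lemma~3.10 there). In \eqref{criterion} we
form a signed count for the same three groups, but weight each root by
its size on $\lambda$. We then use descent to show that the weighted
count is exact. The two problems to which we apply this are not
considered in \cite{duckworth}.

\begin{example}[The conjecture of Benoist and Kobayashi]
Let $H\le G$ be complex semisimple groups. By \cite{BK1} the
representation $L^2(G/H)$ is tempered if and only if
$\varrho_{\f h}\le\varrho_{\f g/\f h}$. In \cite{BK3} Benoist and
Kobayashi conjectured Theorem~\ref{main}(iii). They showed that the
inequality forces an abelian generic stabilizer. Using classification
results they proved the converse when $\f h$ is simple and when
$U=\f g/\f h$. The second case is studied further in \cite{BK4}. As far
as we know the general case has remained open. Our proof uses no
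classification, and parts (i) and (ii) also treat nonabelian
stabilizers.
\end{example}

\begin{example}[Clozel's conjecture]
An unramified representation is of Arthur type if its Satake parameter
is $t\cdot\sigma(\operatorname{diag}(q^{1/2},q^{-1/2}))$, where
$\sigma$ is a homomorphism from $\SL_2$ to the dual group and $t$ is a
compact element which centralizes it. Clozel \cite{clozel}, guided by
Arthur's conjectures and the Burger--Sarnak principle, predicted the
following. If such a representation is restricted or induced, then all
unramified representations weakly contained in the result are of Arthur
type, with a single $\sigma$ which depends only on the original one.
Venkatesh \cite{venkatesh} treated $\GL_n$, its Levi subgroups and
tensor products; see also \cite{LR}. Sakellaridis \cite{sakellaridis}
described the unramified spectrum of spherical varieties.

Since $c$ depends only on $W_E\rho_M$, Theorem~\ref{spectrum} proves
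the prediction for all representations of type $M$ and all pairs
$H\le G$. Suppose that every simple factor of $E$ has type $A$. Then
each $\sigma$ is principal in some $\check M$, and its centralizer in
the adjoint dual group is connected, so that $t$ may be conjugated into
$Z(\check M)$. Hence the conjecture holds in full for such $E$, with
$D$ arbitrary. Other groups have Arthur representations which are not
of type $M$ for any $M$, and for these we do not prove the conjecture.
\end{example}

Several ideas are borrowed. Passing to a nearest point is
Kempf's device \cite{kempf}. The position of $\rho_K$ relative to a
polytope of weights plays a central role in the work of \v Spenko and
Van den Bergh \cite{SV}. The integrality in Lemma~\ref{kernel} is that
of the weights of the spin module of $V$. The norm estimate in
Corollary~\ref{upper} follows the method of Cowling, Haagerup and Howe
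\cite{CHH}. Lemma~\ref{line} adapts the rank one analysis of Knop
\cite{knop95} and Sakellaridis \cite{sakellaridis} to the case of
infinitely many orbits. Lemma~\ref{levi}(ii) is a weak form of a known
description of generic stabilizers; see \cite{panyushev}.

\begin{remarks}
If $\nu,Y\in\f t$, then $\ip\nu Y_K$ is the maximum over the Weyl
group, and it equals $\ip\nu Y$ when both vectors are dominant. We
always have $\ip\nu Y_K\le|\nu||Y|$. If $|\nu|=|Y|$, then equality
holds only when $\nu$ and $Y$ are conjugate. The function $r_V$ is
invariant under $K$ and additive in $V$. If a complex module is viewed
as a real one, then its function $r$ is half the sum of the absolute
values of its weights.
\end{remarks}

The next lemma contains the reductions used in the descent.

\begin{lemma}\label{slice}
Let $K$ act smoothly on a connected manifold $X$ with principal
stabilizer $S$. For $x\in X$ let $V_x=T_xX/T_x(Kx)$.
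\begin{enumerate}
\item The group $S$ is conjugate to a subgroup of $K_x$. The Lie
algebra of a principal stabilizer for $K_x^\circ$ on $V_x$ is conjugate
under $K$ to $\f s$.
\item For $Y\in\f k_x$ we have
$r_{\f k}(Y)-r_{T_xX}(Y)=r_{\f k_x}(Y)-r_{V_x}(Y)$.
\item If $K_x=S$, then $r_{\f k}(\rho_S)-r_{T_xX}(\rho_S)=|\rho_S|^2$.
\item If $S_1\le S_2$ are closed subgroups of $K$, then
$|\rho_{S_1}|\le|\rho_{S_2}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the slice and principal orbit theorems
\cite{bredon}. Part (ii) holds because
$T_xX\cong\f k/\f k_x\oplus V_x$ as a $K_x$-module. If $K_x=S$, then
$S$ acts trivially on $V_x$, which gives (iii). For (iv) we have
$|\rho_{S_1}|^2=r_{\f s_1}(\rho_{S_1})\le r_{\f s_2}(\rho_{S_1})
\le|\rho_{S_2}||\rho_{S_1}|$.
\end{proof}

\section{Stabilizers}

In this section we prove Theorem~\ref{main}. We write
$Y_0=\rho_K-z$ and $c_V=r_{\f k}-r_V$. Since $z$ is the nearest point
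of a convex set, it maximizes $\ip{\,\cdot\,}{Y_0}$ on $Z_V$. Thus
\begin{equation}\label{support}
r_V(Y_0)=\ip{z}{Y_0}.
\end{equation}

\begin{lemma}\label{nearest}
For each simple root $\alpha$ the numbers $\ip{z}{\alpha^\vee}$ and
$\ip{Y_0}{\alpha^\vee}$ are nonnegative and have sum $1$. Moreover
$c_V(Y)\le\ip{Y_0}{Y}_K$ for all $Y\in\f k$, and $c_V(Y_0)=|Y_0|^2$.
\end{lemma}

\begin{proof}
The sum is $\ip{\rho_K}{\alpha^\vee}=1$. The polytope $Z_V$ is stable
under the reflection $s_\alpha$, so
\[
0\ge\ip{s_\alpha z-z}{Y_0}=-\ip{z}{\alpha^\vee}\ip{\alpha}{Y_0}.
\]
Hence the two numbers have nonnegative product, and so both are
nonnegative. In particular $Y_0$ is dominant.

By invariance it suffices to prove the inequality for dominant
$Y\in\f t$. For such $Y$ we have
$c_V(Y)=\ip{\rho_K}{Y}-r_V(Y)\le\ip{\rho_K-z}{Y}$. By \eqref{support}
equality holds at $Y=Y_0$.
\end{proof}

The next lemma supplies the vector through which we descend. It is here
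that we need $V$ to be real.

\begin{lemma}\label{kernel}
If $V\ne0$, then $Y_0$ annihilates a nonzero vector of $V$.
\end{lemma}

\begin{proof}
Suppose not. Then no weight of $V_\C$ is orthogonal to $Y_0$. So
$r_V(Y_0)>0$, and $\ip{\,\cdot\,}{Y_0}$ has a unique maximum on $Z_V$,
namely
\begin{equation}\label{vertex}
z=\frac12\sum_{\ip{\mu}{Y_0}>0}\mu .
\end{equation}

Let $\alpha$ be a simple root. We claim that $\ip{z}{\alpha^\vee}$ is
an integer. View $V$ as a module for the corresponding $\SU_2$, and let
$V^-$ be the subspace on which $-1\in\SU_2$ acts as $-1$. Every
irreducible summand of $V^-$ is quaternionic, so $4$ divides
$\dim V^-$. Now $\dim V^-$ is the number of weights $\mu$ for which
$\ip{\mu}{\alpha^\vee}$ is odd, and exactly half of these occur in
\eqref{vertex}. Thus $\ip{2z}{\alpha^\vee}$ is a sum of integers of
which an even number are odd. This proves the claim.

By Lemma~\ref{nearest} the integer $\ip{z}{\alpha^\vee}$ is $0$ or $1$.
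If it were $1$, then $s_\alpha$ would fix $Y_0$, and hence would fix
$z$ by \eqref{vertex}, which is absurd. So $z$ is orthogonal to every
root, and therefore to $\rho_K$. Now \eqref{support} gives
$r_V(Y_0)=-|z|^2\le0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We prove (i) and (ii) together by induction on $\dim K$. Removing the
fixed subspace of $K$ changes none of $S$, $r_V$ and $Z_V$, so we may
assume that $K$ fixes no nonzero vector. If $V=0$, then $S=K$ and
$z=0$, and there is nothing to prove.

Otherwise Lemma~\ref{kernel} gives $v\ne0$ with $Y_0\in\f k_v$. Since
$K$ is connected and does not fix $v$, we have $\dim K_v<\dim K$. Apply
(ii) to $K_v^\circ$ acting on the slice $V_v$. With
Lemma~\ref{slice}(i),(ii) and Lemma~\ref{nearest} this gives
\[
|Y_0|^2=c_V(Y_0)=r_{\f k_v}(Y_0)-r_{V_v}(Y_0)\le|\rho_S||Y_0|.
\]
Hence $|Y_0|\le|\rho_S|$. On the other hand Lemma~\ref{slice}(iii) and
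Lemma~\ref{nearest} give
\[
|\rho_S|^2=c_V(\rho_S)\le\ip{Y_0}{\rho_S}_K\le|Y_0||\rho_S|.
\]
It follows that $|Y_0|=|\rho_S|$ and that equality holds throughout. So
$Y_0$ is conjugate to $\rho_S$. This proves (i), and (ii) now follows
from Lemma~\ref{nearest}.

For (iii) let $K$ be the simply connected compact group with
$\f k_\C=\f h$. Since $U$ is orthogonal, $U=V_\C$ for a real $K$-module
$V$. The stabilizer in $\f h$ of $v\in V$ is $(\f k_v)_\C$, and the
vectors of $V$ with principal stabilizer are Zariski dense in $U$. So
the generic stabilizer in $\f h$ is conjugate to $\f s_\C$, and it is
abelian if and only if $\rho_S=0$. By (ii) this holds if and only if
$r_{\f k}\le r_V$. Finally, $\varrho_U$ and $\varrho_{\f h}$ depend
only on the hyperbolic part of an element, which is conjugate into
$i\f t$. For $Y\in\f t$ we have $\varrho_U(iY)=2r_V(Y)$ and
$\varrho_{\f h}(iY)=2r_{\f k}(Y)$.
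\end{proof}

\begin{cor}\label{manifold}
Let $K$ act smoothly on a connected manifold $X$ with principal
stabilizer $S$. If $x\in X$ and $Y\in\f k_x$, then
$r_{\f k}(Y)-r_{T_xX}(Y)\le\ip{\rho_S}{Y}_K$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main}(ii) to $K_x^\circ$ acting on $V_x$, and use
Lemma~\ref{slice}(i),(ii).
\end{proof}

\section{Decay}

We prove Theorem~\ref{spectrum} by bounding the real part of a Satake
parameter from both sides. This section gives the upper bound and the
next gives the lower bound.

\begin{remarks}\label{notation}
The following notation is in force for the rest of the paper. Let
$X=G/P$. By induction in stages, in both cases $\Pi$ is the restriction
to $D(F)$ of $\Ind_{P(F)}^{G(F)}\psi$.

Fix an embedding of $F$ in $\C$. Let $K$ be a maximal compact subgroup
of $D(\C)$ containing the maximal compact subgroup of $T_D(\C)$. We
identify the Lie algebra of the latter with $\f a_D$, and extend the
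inner product to an invariant one on $\f k$. Let $S$ be a principal
stabilizer for $K$ on $X(\C)$. For $\lambda\in\f a_D$ put
\[
\|\lambda\|_S=\ip{\rho_S}{\lambda}_K .
\]
This is a $W_D$-invariant seminorm, since $-\rho_S$ is conjugate to
$\rho_S$.

After conjugating $G_\cO$ and $H_\cO$ we may assume that their vertices
lie in the apartments of $T_G$ and $T_H$. We give each of them volume
$1$. For a dominant cocharacter $\mu$ of $T_D$, let $f_\mu$ be the
characteristic function of $D_\cO\varpi^\mu D_\cO$. An unramified
character $\chi$ of $T_D(F)$ corresponds to the point $s\in\check T_D$
with $s(\lambda)=\chi(\varpi^\lambda)$. We define $\re s\in\f a_D$ by
$|s(\lambda)|=q^{\ip{\re s}{\lambda}}$. The letters $C$ and $d$ denote
constants which may depend on the vectors and compact sets involved,
but not on cocharacters.
\end{remarks}

\begin{lemma}\label{count}
We have $c(\lambda)\le\|\lambda\|_S$ for all $\lambda\in\f a_H$. The
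maximum of $2c(\lambda)-|\lambda|^2$ on $\f a_H$ is $|\rho_S|^2$, and
every point where it is attained is conjugate under $K$ to $\rho_S$.
\end{lemma}

\begin{proof}
Counting weights, we find for $\lambda\in\f a_E$ that
\[
r_{\f g/\f p}(\lambda)=
\begin{cases}
\ip{\rho_G}{\lambda}_G-\ip{\rho_M}{\lambda}_M&\text{if }E=G,\\
2\ip{\rho_G}{\lambda}_G-\ip{\rho_H}{\lambda}_H-\ip{\rho_M}{\lambda}_M
&\text{if }E=H.
\end{cases}
\]
Also $r_{\f k}(\lambda)=\ip{\rho_D}{\lambda}_D$ on $\f a_D$. So in both
cases, for $\lambda\in\f a_H$ and $w\in W_E$,
\begin{equation}\label{fixedpoint}
r_{\f k}(\lambda)-r_{\f g/\f p}(w\lambda)=
\ip{\rho_H}{\lambda}_H+\ip{\rho_M}{w\lambda}_M-\ip{\rho_G}{\lambda}_G .
\end{equation}
The maximum of the right side over $w\in W_E$ is $c(\lambda)$. The
point $x=w^{-1}P$ is fixed by $T_H$, and
$r_{T_xX}(\lambda)=r_{\f g/\f p}(w\lambda)$. Thus
Corollary~\ref{manifold} gives $c(\lambda)\le\|\lambda\|_S$.

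Now take a point $x=gP$ with $K_x=S$. The vector $\rho_S$ generates a
compact torus in $gP(\C)g^{-1}$. So, changing $g$ within its coset, we
may assume that $\lambda'=\Ad(g^{-1})\rho_S$ lies in $\f a_E$. If
$E=H$, put $\lambda=\lambda'$ and $w=1$. Then $\lambda$ is conjugate to
$\rho_S$ under $G(\C)$, and hence under $K$. If $E=G$, let
$\lambda\in\f a_H$ be a $K$-conjugate of $\rho_S$. Then
$\lambda'=w\lambda$ for some $w\in W_G$. In either case
Lemma~\ref{slice}(iii) shows that the left side of \eqref{fixedpoint}
equals $|\rho_S|^2$. Therefore
$2c(\lambda)-|\lambda|^2\ge|\rho_S|^2$.

For arbitrary $\lambda\in\f a_H$ we have
\[
2c(\lambda)-|\lambda|^2\le2\|\lambda\|_S-|\lambda|^2
\le2|\rho_S||\lambda|-|\lambda|^2\le|\rho_S|^2 .
\]
Equality forces $|\lambda|=|\rho_S|$ and
$\ip{\rho_S}{\lambda}_K=|\rho_S|^2$, so that $\lambda$ is conjugate to
$\rho_S$.
\end{proof}

\begin{lemma}\label{coefficients}
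The space of $D_\cO$-fixed vectors of $\Pi$ is the closed span of
vectors $\xi$ which satisfy, for all dominant $\mu$,
\[
|\ip{\Pi(f_\mu)\xi}{\xi}|\le
C(1+|\mu|)^d\,q^{\ip{\rho_D}{\mu}+\|\mu\|_S}.
\]
\end{lemma}

\begin{proof}
We use three standard facts, valid for either of our groups; see
\cite[4.4.4]{BT} and \cite[I.1, II.1]{waldspurger}. We state them for
$E$. The volume of $E_\cO\varpi^\lambda E_\cO$ is at most
$Cq^{2\ip{\rho_E}{\lambda}_E}$. The Iwasawa projection of this set lies
in the convex hull of $W_E\lambda$. The Harish-Chandra function
satisfies
$\Xi(\varpi^\lambda)\le C(1+|\lambda|)^dq^{-\ip{\rho_E}{\lambda}_E}$.

Let $v$ be a smooth vector of $\pi=\Ind_{P(F)}^{E(F)}\psi$. It is
bounded pointwise by a multiple of the spherical vector of
$\Ind_{P(F)}^{E(F)}1$. The matrix coefficient of that vector is the
spherical function with real parameter $\pm\rho_M$. By the second fact
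its value at $\varpi^\lambda$ is at most
$q^{\ip{\rho_M}{\lambda}_E}\,\Xi(\varpi^\lambda)$. Hence
\begin{equation}\label{decay}
|\ip{\pi(g)v}{v}|\le
C(1+|\lambda|)^d\,q^{\ip{\rho_M}{\lambda}_E-\ip{\rho_E}{\lambda}_E}
\qquad(g\in E_\cO\varpi^\lambda E_\cO).
\end{equation}

Suppose that $E=G$. Take $\xi$ to be any smooth vector of $\pi$ fixed
by $H_\cO$; these are dense in the fixed space. Then
$\ip{\Pi(f_\mu)\xi}{\xi}$ equals
$\vol(H_\cO\varpi^\mu H_\cO)\ip{\pi(\varpi^\mu)\xi}{\xi}$. By
\eqref{decay} its absolute value is at most
$C(1+|\mu|)^dq^{\ip{\rho_H}{\mu}+c(\mu)}$, and Lemma~\ref{count}
applies.

Suppose that $E=H$. Let $\varphi\in C_c^\infty(G(F))$ be left invariant
under $G_\cO$, let $v$ be a smooth vector of $\pi$, and put
$\xi(g)=\int_{H(F)}\varphi(gh)\pi(h)v\,dh$. These vectors span a dense
subspace of the fixed space. Unfolding gives
\[
\ip{\Pi(f_\mu)\xi}{\xi}=
\int_{H(F)}(\varphi^**f_\mu*\varphi)(h)\,\ip{\pi(h)v}{v}\,dh .
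\]
The function $\varphi^**f_\mu*\varphi$ is bounded by
$\|\varphi\|_1^2$. It is supported in $\Omega\varpi^\mu\Omega$ for a
compact set $\Omega$ independent of $\mu$. Multiplication by a compact
set changes the Cartan projection by a bounded amount. So this support
meets $H_\cO\varpi^\lambda H_\cO$ only if $\lambda$ lies within a
bounded distance of $W_G\mu$, and there are boundedly many such
$\lambda$. By \eqref{decay}, each of them contributes at most
\[
C(1+|\lambda|)^dq^{\ip{\rho_H}{\lambda}_H+\ip{\rho_M}{\lambda}_H}
=C(1+|\lambda|)^dq^{\ip{\rho_G}{\lambda}_G+c(\lambda)} .
\]
By Lemma~\ref{count} the last exponent is at most
$\ip{\rho_G}{\lambda}_G+\|\lambda\|_S$. This differs from
$\ip{\rho_G}{\mu}+\|\mu\|_S$ by a bounded amount.
\end{proof}

\begin{cor}\label{upper}
Let $s$ be the Satake parameter of an unramified irreducible
representation weakly contained in $\Pi$. Then
$|\re s|^2\le\ip{\rho_S}{\re s}_K$.
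\end{cor}

\begin{proof}
For a finite dimensional module $R$ of the dual group, let $h_R$ be the
element of the spherical Hecke algebra whose Satake transform is the
character of $R$. Then $h_{R\otimes R'}=h_R*h_{R'}$ and
$h_R^*=h_{R^*}$. The formula of Lusztig and Kato \cite{kato,gross}
gives
\[
h_R=\sum_{\mu\ \mathrm{dominant}}a_\mu\,q^{-\ip{\rho_D}{\mu}}f_\mu,
\qquad 0\le a_\mu\le\dim R_\mu ,
\]
where $R_\mu$ is the weight space. Here $a_\mu$ is the value at
$q^{-1}$ of the $q$-analogue of $\dim R_\mu$.

Let $R$ be irreducible with highest weight $\lambda$. The weights $\mu$
of $(R^*\otimes R)^{\otimes n}$ satisfy $|\mu|\le2n|\lambda|$ and
$\|\mu\|_S\le2n\|\lambda\|_S$. So for $\xi$ as in
Lemma~\ref{coefficients} we get
\[
\ip{\Pi(h_R^**h_R)^n\xi}{\xi}\le
C(1+2n|\lambda|)^d(\dim R)^{2n}q^{2n\|\lambda\|_S}.
\]
Let $n\to\infty$ and apply the spectral theorem. The vectors $\xi$ span
a dense subspace of the fixed space, and $\Pi(h_R)$ vanishes on the
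orthogonal complement of that space. Hence
$\|\Pi(h_R)\|\le\dim R\cdot q^{\|\lambda\|_S}$. By weak containment the
character of $R$ at $s$ obeys the same bound.

Now let $\lambda$ be any cocharacter. By Weyl's character formula the
orbit sum $\sum_{w\in W_D}e^{nw\lambda}$ is a signed sum of at most
$|W_D|$ irreducible characters. Their highest weights lie in the convex
hull of $nW_D\lambda$, so their degrees grow polynomially in $n$.
Therefore
\[
\Big|\sum_{w\in W_D}s(w\lambda)^n\Big|\le Cn^dq^{n\|\lambda\|_S}
\qquad(n\ge1),
\]
with constants which may now depend on $\lambda$. The upper limit of
the $n$th root of a power sum is the largest modulus of its terms. Thus
$\ip{\re s}{\lambda}\le\|\lambda\|_S$. This extends to all
$\lambda\in\f a_D$ by homogeneity and continuity, and we take
$\lambda=\re s$.
\end{proof}

\section{Double cosets}

Fix a Borel subgroup $B\ge T_D$ of $D$. The lower bound comes from the
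collection $\double BGP$, which is usually infinite. We show that a
condition imposed by any one double coset can be moved to a generic
double coset in the same $D$-orbit. There it is governed by the
following local structure theorem.

\begin{theorem}[{\cite{BLV}, \cite[Section 2]{knop94}}]\label{LST}
Let $Y$ be a homogeneous space for $D$ over $\C$. Let $Q\ge B$ be the
largest subgroup which stabilizes every $B$-stable prime divisor of
$Y$, and let $L\ge T_D$ be its Levi factor. There are a dense open
$Q$-stable subset $Y^0$ and an $L$-stable closed subvariety
$Z\subseteq Y^0$ such that $[L,L]$ acts trivially on $Z$ and the map
$R_u(Q)\times Z\to Y^0$ is an isomorphism.
\end{theorem}

\begin{remark}
Let $\cB$ be the variety of Borel subgroups of $D$, and let $\chi$ be
an unramified character of $T_D(F)$. For $B'\in\cB(F)$ the quotient
$B'/R_u(B')$ is canonically $T_D$, so $\chi$ gives a character
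$\chi_{B'}$ of $B'(F)$. We write
$\delta_{B'}=|{\det\Ad_{\f b'}}|$. Let $J$ be an $F$-subgroup of $D$
and $\nu$ a character of $J(F)$. We call $B'$ \emph{admissible for
$\chi$}, relative to $(J,\nu)$, if
\begin{equation}\label{admissible}
\chi_{B'}=\nu\cdot\delta_{B'}^{1/2}\cdot
|{\det\Ad_{\f j\cap\f b'}}|^{-1}
\qquad\text{on }(J\cap B')^\circ(F).
\end{equation}
This property is preserved by conjugating $B'$ under $J(F)$.
\end{remark}

\begin{lemma}\label{mackey}
Decompose $\Pi$ as a direct integral over the unitary dual of $D(F)$.
For almost every unramified $\tau$ there are a character $\chi$
representing its Satake parameter, a point $x\in X(F)$ and a character
$\nu$ of $D_x(F)$, such that $B$ is admissible for $\chi$ relative to
$(D_x,\nu)$.
\end{lemma}

\begin{proof}
The set $G(F)/P(F)$ is open and closed in $X(F)$. The representation
$\Pi$ is the completion of the space $\cS$ of locally constant,
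compactly supported sections of an equivariant line bundle on this set.
The space $\cS$ has countable dimension. So, by the
Gelfand--Kostyuchenko theorem \cite{bernstein}, for almost every $\tau$
there is a nonzero equivariant map from $\cS$ to the smooth vectors of
$\tau$. If $\tau$ is unramified, these embed in the principal series of
a character $\chi$ which represents the Satake parameter. Evaluation at
the identity then gives a nonzero functional on $\cS$ which transforms
under $B(F)$ by $\chi\delta_B^{1/2}$.

For an algebraic action over $F$, the existence of a nonzero
equivariant distribution implies the existence of one on a single orbit
\cite[6.9 and 6.15]{BZ}. Let $B(F)x$ be such an orbit, let $J=D_x$, and
let $\nu$ be the character by which $J(F)$ acts on the fiber over $x$.
An equivariant distribution on this orbit exists only if the twist of
the line bundle by $(\chi\delta_B^{1/2})^{-1}$ is the bundle of
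densities. This means that
\[
\chi\delta_B^{1/2}=\nu\cdot|{\det\Ad_{\f b/(\f j\cap\f b)}}|
\qquad\text{on }(J\cap B)(F),
\]
which implies \eqref{admissible}.
\end{proof}

In the next three lemmas $(J,\nu)$ is fixed. For a simple root
$\alpha$, an $\alpha$-line is a fiber of the projection $\pi_\alpha$
from $\cB$ to the variety of minimal parabolic subgroups of type
$\alpha$.

\begin{lemma}\label{line}
Let $B'$ be admissible for $\chi$. Then infinitely many $F$-points of
the $\alpha$-line through $B'$ are admissible for $\chi$ or for
$s_\alpha\chi$.
\end{lemma}

\begin{proof}
Let $\ell$ be the line, let $P'$ be the corresponding parabolic
subgroup, and let $I=(J\cap P')^\circ$. The group $I(F)$ is Zariski
dense in $I$. So if $I$ does not fix the point $B'$ of $\ell$, then the
$I(F)$-orbit of $B'$ is infinite. All its points are admissible for
$\chi$.

Suppose that $I$ fixes $B'$. Then $I=(J\cap B')^\circ$. Let
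$B''\ne B'$ be an $F$-point of $\ell$ and put $I''=(J\cap B'')^\circ$,
so that $I''\le I\cap B''$. View $\alpha$ as a character of $B'$. The
group $B'\cap B''$ acts on the tangent space of $\ell$ at $B''$ by
$\alpha$, and on its $F$-points we have
\[
(s_\alpha\chi)_{B''}=\chi_{B'},\qquad
\delta_{B''}^{1/2}=\delta_{B'}^{1/2}|\alpha|^{-1}.
\]
We claim that, for all but finitely many $B''$,
\[
\det\Ad_{\f i}=\alpha\cdot\det\Ad_{\f i''}\qquad\text{on }I''.
\]
If $I$ acts trivially on $\ell$, then $I''=I$ and $\alpha$ is trivial
on $I$, so the claim holds. Otherwise all but finitely many $B''$ lie
in an open $I$-orbit. For these, $\f i/\f i''$ is the tangent space at
$B''$, and again the claim holds.

Substituting these three identities into \eqref{admissible} shows that
$B''$ is admissible for $s_\alpha\chi$.
\end{proof}

\begin{lemma}\label{dense}
Suppose that some Borel subgroup is admissible for $\chi$. Then there
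is $w\in W_D$ such that the Borel subgroups admissible for $w\chi$ are
Zariski dense in $\cB$.
\end{lemma}

\begin{proof}
Let $A_w$ be the set of Borel subgroups admissible for $w\chi$. Among
the irreducible components of the closures of all the $A_w$, choose one
of largest dimension. Call it $\Gamma$, and say that it belongs to
$A_w$.

Suppose that $\Gamma\ne\cB$. Any two points of $\cB$ are joined by a
chain of lines, so for some $\alpha$ the set $\Gamma$ is not a union of
$\alpha$-lines. Then $\pi_\alpha^{-1}\pi_\alpha(\Gamma)$ is irreducible
of dimension $\dim\Gamma+1$. By Lemma~\ref{line}, the closure of
$A_w\cup A_{s_\alpha w}$ contains the $\alpha$-line through each point
of $A_w\cap\Gamma$. These points are dense in $\Gamma$, so the closure
contains $\pi_\alpha^{-1}\pi_\alpha(\Gamma)$. This contradicts the
choice of $\Gamma$.
\end{proof}

\begin{lemma}\label{levi}
Let $J=D_x$ with $x\in X(F)$, and let $L$ be the Levi subgroup attached
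to $Y=Dx$ by Theorem~\ref{LST}.
\begin{enumerate}
\item If some Borel subgroup is admissible for $\chi$, then a
$W_D$-conjugate of $\chi$ lies in $q^{\rho_L}Z(\check L)$.
\item We have $|\rho_S|\le|\rho_L|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The groups $Q$ and $L$ are standard, so they are defined over $F$.
The Borel subgroups $gBg^{-1}$ with $g^{-1}x\in Y^0$ form a dense open
subset of $\cB$. By Lemma~\ref{dense}, after replacing $\chi$ by a
conjugate, one of them with $g\in D(F)$ is admissible for $\chi$.
Conjugating by $g^{-1}$, we may assume that $x\in Y^0$ and that $B$
itself is admissible.

By Theorem~\ref{LST} the projection $J\cap Q\to Q/R_u(Q)=L$ is
injective and its image contains $[L,L]$. Since the characteristic is
zero, it is an $F$-isomorphism onto its image. Let $\alpha$ be a simple
root of $L$. The corresponding homomorphism $\SL_2\to L$ therefore
lifts to an $F$-homomorphism $\SL_2\to J\cap Q$. Let $t(a)$ be the
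image of $\operatorname{diag}(a,a^{-1})$, for $a\in F^\times$. It lies
in $(J\cap B)^\circ(F)$ and projects to $\alpha^\vee(a)$.

Since $\SL_2(F)$ is perfect, we have $\nu(t(a))=1$. Also
$\delta_B^{1/2}(t(a))=|a|$. The Lie algebra $\f j\cap\f b$ projects
isomorphically onto the sum of the positive root spaces of $L$ and a
subspace of the Lie algebra of $T_D$. So the determinant of $t(a)$ on
it is $a^{\ip{2\rho_L}{\alpha^\vee}}=a^2$. Now \eqref{admissible} gives
$\chi(\alpha^\vee(a))=|a|^{-1}$. Taking $a=\varpi$, we see that
$q^{-\rho_L}\chi$ is trivial on the simple coroots of $L$. Hence it
lies in $Z(\check L)$.

(ii) Choose an effective $B$-stable divisor on $Y$ whose stabilizer is
exactly $Q$. A finite cover of $D$ acts on the associated line bundle.
The canonical section is a highest weight vector in an irreducible
module $R$ of sections, and its line has stabilizer $Q$. Since $Y$ is
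homogeneous, $R$ has no base points. So it defines an equivariant map
$\phi$ from $Y$ to the space of lines in $R^*$.

The closure of the image of $\phi$ contains the lowest weight line. The
stabilizer of that line in $K$ is the compact form $K\cap L(\C)$ of
$L$. By the slice theorem, all nearby points have stabilizers conjugate
to subgroups of $K\cap L(\C)$. Since $K_y\le K_{\phi(y)}$, the same is
true of some point $y\in Y(\C)\subseteq X(\C)$. Now apply
Lemma~\ref{slice}(i),(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spectrum}]
Lemma~\ref{count} proves the first statement and shows that $\lambda_0$
is conjugate to $\rho_S$.

Let $\Sigma\subseteq\check T_D/W_D$ be the union of the images of the
sets $q^{\rho_L}Z(\check L)$, over the standard Levi subgroups with
$|\rho_L|\ge|\rho_S|$. This set is closed. By Lemmas~\ref{mackey}
and~\ref{levi}, almost every unramified representation in the
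decomposition of $\Pi$ has its parameter in $\Sigma$. The unramified
representations form an open subset of the unitary dual, on which the
Satake parameter is continuous. So those with parameter outside
$\Sigma$ form an open set of measure zero, and none of them is weakly
contained in $\Pi$.

Now let $\tau$ be unramified and weakly contained in $\Pi$. Its
parameter can be written $s=q^{\rho_L}t$, with $t\in Z(\check L)$ and
$|\rho_L|\ge|\rho_S|$. The vector $\re t$ is orthogonal to the roots of
$L$, so
\[
|\re s|^2=|\rho_L|^2+|\re t|^2\ge|\rho_S|^2 .
\]
On the other hand Corollary~\ref{upper} gives
\[
|\re s|^2\le\ip{\rho_S}{\re s}_K\le|\rho_S||\re s| .
\]
Hence equality holds everywhere. Thus $\re t=0$, so that $t$ is
compact, and $\rho_L=\re s$ is conjugate under $K$ to $\rho_S$. Finally
$\rho_L$ and $\lambda_0$ both lie in $\f a_D$, so they are conjugate
under $W_D$.
\end{proof}

We close by evaluating the criterion on a family from \cite{duckworth}.

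\begin{example}
Let $G=\Sp_{2n}$ and $H=\Sp_{2n_1}\times\dots\times\Sp_{2n_r}$, where
the $n_i$ are positive and have sum $n$. Let $P\le G$ be the stabilizer
of a maximal totally singular subspace. By \cite[Theorem 1]{duckworth}
the collection $\double HGP$ is infinite when $r\ge4$. Suppose that
$m=2n_1-n$ is positive, and consider restriction.

In the standard coordinates
$c(\lambda)=\ip{\rho_H}{\lambda}_H-\ip{\beta}{\lambda}_G$, where
$\beta_j=\frac{n+1}2-\lfloor j/2\rfloor$. Let $\lambda_0$ have
coordinates $\frac{m+1}2-\lceil j/2\rceil$ for $j\le m$, and zero for
$j>m$. The first $m$ coordinates of $\rho_H-\lambda_0$ agree with those
of $\beta$. Put $k=n-n_1$. The other coordinates of $\rho_H-\lambda_0$
are weakly majorized by $(k,k,k-1,k-1,\dots,1,1)$, which in turn is
weakly majorized by $(\beta_{m+1},\dots,\beta_n)$. So
$\rho_H-\lambda_0$ lies in the convex hull of $W_G\beta$.

It follows that $c(\lambda)\le\ip{\lambda_0}{\lambda}_H$, with equality
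at $\lambda_0$. Thus $\lambda_0$ maximizes
$2c(\lambda)-|\lambda|^2$. It is the dominant conjugate of
$\rho_{\GL_m}$, where $\GL_m\le\Sp_{2n_1}$. So for every $r$, each
unramified representation weakly contained in the restriction has type
$\GL_m\times\GL_1^{\,n-m}$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BK1} Y. Benoist and T. Kobayashi, \emph{Tempered reductive
homogeneous spaces}, J. Eur. Math. Soc. 17 (2015).

\bibitem{BK3} Y. Benoist and T. Kobayashi, \emph{Tempered homogeneous
spaces III}, J. Lie Theory 31 (2021).

\bibitem{BK4} Y. Benoist and T. Kobayashi, \emph{Tempered homogeneous
spaces IV}, J. Inst. Math. Jussieu 22 (2023).

\bibitem{bernstein} J. Bernstein, \emph{On the support of Plancherel
measure}, J. Geom. Phys. 5 (1988).

\bibitem{BZ} I. N. Bernstein and A. V. Zelevinsky,
\emph{Representations of the group $GL(n,F)$ where $F$ is a
non-archimedean local field}, Russian Math. Surveys 31 (1976).

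\bibitem{bredon} G. E. Bredon, \emph{Introduction to Compact
Transformation Groups}, Academic Press, 1972.

\bibitem{BLV} M. Brion, D. Luna and T. Vust, \emph{Espaces homog\`enes
sph\'eriques}, Invent. Math. 84 (1986).

\bibitem{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un
corps local I}, Publ. Math. IH\'ES 41 (1972).

\bibitem{clozel} L. Clozel, \emph{Combinatorial consequences of
Arthur's conjectures and the Burger--Sarnak method}, Int. Math. Res.
Not. (2004).

\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$
matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem{duckworth} W. E. Duckworth, \emph{A classification of certain
finite double coset collections in the classical groups},
arXiv:math/0309446.

\bibitem{gross} B. H. Gross, \emph{On the Satake isomorphism}, in
Galois Representations in Arithmetic Algebraic Geometry, Cambridge
Univ. Press, 1998.

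\bibitem{kato} S. Kato, \emph{Spherical functions and a $q$-analogue of
Kostant's weight multiplicity formula}, Invent. Math. 66 (1982).

\bibitem{kempf} G. R. Kempf, \emph{Instability in invariant theory},
Ann. of Math. 108 (1978).

\bibitem{knop94} F. Knop, \emph{The asymptotic behavior of invariant
collective motion}, Invent. Math. 116 (1994).

\bibitem{knop95} F. Knop, \emph{On the set of orbits for a Borel
subgroup}, Comment. Math. Helv. 70 (1995).

\bibitem{LR} E. Lapid and J. Rogawski, \emph{On a result of Venkatesh
on Clozel's conjecture}, Contemp. Math. 489 (2009).

\bibitem{panyushev} D. I. Panyushev, \emph{Complexity and rank of
actions in invariant theory}, J. Math. Sci. 95 (1999).

\bibitem{sakellaridis} Y. Sakellaridis, \emph{On the unramified
spectrum of spherical varieties over $p$-adic fields}, Compos. Math.
144 (2008).

\bibitem{SV} \v S. \v Spenko and M. Van den Bergh,
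\emph{Semi-orthogonal decompositions of GIT quotient stacks}, Selecta
Math. 27 (2021).

\bibitem{venkatesh} A. Venkatesh, \emph{The Burger--Sarnak method and
operations on the unitary dual of $GL(n)$}, Represent. Theory 9 (2005).

\bibitem{waldspurger} J.-L. Waldspurger, \emph{La formule de Plancherel
pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst.
Math. Jussieu 2 (2003).

\end{thebibliography}

\end{document}
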